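\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\ep}{\varepsilon}
\newcommand{\dbar}{\overline\partial}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\thesubsection}{\arabic{subsection}}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corr}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{deff}[theorem]{Definition}
\numberwithin{equation}{subsection}

\begin{document}

\noindent{\large\bf The resonances of random potentials on a convex set in $\R^2$, and Weyl's law.}

\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
{\bf Abstract}\par
We study Schr\"odinger operators in the plane whose potential is supported in an arbitrary convex body $K$. After adding a smooth random term to any such potential, we show that almost surely each nonphysical sheet carries $(c_K+o(1))r^2$ resonances of modulus at most $r$, and that the rescaled resonances have a deterministic limiting distribution. The constant and the distribution are given by a minimization problem on a cylinder. Along the way we show that $c_K$ is the best constant in the upper bound for the integrated counting function of all potentials supported in $K$.

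\subsection{Introduction}\par
Resonances take the place of eigenvalues when waves can escape to infinity, and it is a long-standing problem whether they obey an analogue of Weyl's law. In more than one dimension, the asymptotic formulas known to us for the full counting function of a compactly supported potential all concern the ball. We will settle the problem for almost every potential on any convex set in the plane.

On the line, Zworski showed that the number of resonances of modulus at most $r$ is asymptotic to $2r/\pi$ times the length of the convex hull of the support, \cite{Z1}. In odd dimensions $n\geq3$ he found asymptotics $cr^n$ for radial potentials with a jump at the boundary of a ball, \cite{Z2}. Stefanov identified this constant and showed that it governs the upper bound for all potentials on the ball, \cite{Ste}. In the plane an upper bound $O(r^2)$ on each sheet is due to Vodev, \cite{Vo}. Some potentials must be excluded from any Weyl law, since Christiansen has constructed complex ones with no nonzero resonances, \cite{C1}.

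More is known for generic potentials. In even dimensions Christiansen and Hislop proved that the counting function generically has the maximal order of growth on each sheet, \cite{CH}. For a ball in odd dimensions, Dinh and Vu extended Zworski's asymptotics to generic potentials, \cite{DV}, building on \cite{C2}, and the limiting distribution is described in \cite{C2}, \cite{DN}. Recently Cunningham showed that generic potentials on a ball attain the optimal upper bound in any dimension, \cite{Cu}. These results rest on comparison with a radial example, where variables separate. For strictly convex sets Sj\"ostrand proved a semiclassical Weyl law for random potentials, which counts the resonances in a thin rectangle along the real axis, \cite{Sj}. The example of the ball shows that a positive proportion of the resonances lie far from that axis, and these must be counted as well.

Let $K\subset\R^2$ be a convex body, that is, a compact convex set with interior points. Let $V$ be a bounded real or complex potential vanishing outside $K$. The cut-off resolvent of $-\Delta+V$ at energy $\lambda^2$ continues meromorphically from $0<\arg\lambda<\pi$ to the logarithmic cover of $\C\setminus\{0\}$, and its poles are the resonances. For $m\neq0$ let $n_m(r)$ be the number of them, with multiplicity, which satisfy $1\le|\lambda|\le r$ and lie on the sheet
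$$\Lambda_m=\{m\pi<\arg\lambda<(m+1)\pi\}.$$

Fix a nonzero $\chi\in C_c^\infty((0,1)^2)$ with $0\le\chi\le1$, and let $\chi_Q$ be its rescaled copy in a square $Q$. Let $\mathcal Q_j$ be the set of dyadic squares of side $2^{-j}$ contained in $K$. Our random potential is
$$W=\sum_{j\geq0}e^{-j^2}\sum_{Q\in\mathcal Q_j}\xi_Q\,\chi_Q,$$
where the $\xi_Q$ are independent and uniformly distributed on $[-1,1]$. It is real, smooth on $\R^2$, and supported in $K$.

To describe the answer, let $Z=\C/2\pi\Z$, with coordinate $\alpha=x+iy$, and let $\omega(\alpha)=(\cos\alpha,\sin\alpha)$. Let $H(b)=\max_{X\in K}b\cdot X$. For $0<\theta<\pi$ put
$$b=\Im\big(e^{i\theta}\omega(\alpha)\big),\qquad \varphi_1=H(b),\qquad\varphi_2=H(-b).$$
Call $K$ {\it regular} if its boundary is smooth with positive curvature. In that case set
$$I(v_1,v_2)=\frac1{4\pi}\sum_{i=1}^2\int_Z\big(|\nabla v_i|^2+2v_i\Delta\varphi_i\big)\,dx\,dy,\qquad h_K(\theta)=\inf I(v_1,v_2).$$
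The infimum is over nonnegative $v_1,v_2\in C_c^\infty(Z)$ such that $v_1+v_2\geq\varphi_1+\varphi_2$ on some smooth simple closed curve going around the cylinder. For any other convex body, $h_K$ is the infimum of $h_{K'}$ over regular $K'\supset K$. Finally let
$$c_K=\frac1\pi\int_0^\pi h_K(\theta)\,d\theta,$$
and let $\Phi_K(re^{i\theta})=r^2h_K(\theta)$ in the upper half-plane and $\Phi_K=0$ elsewhere. We will prove the following.

\begin{theorem}\label{Weyl}
Let $K\subset\R^2$ be a convex body, let $V_0$ be any bounded potential vanishing outside $K$, and let $V=V_0+W$. Then $0<c_K<\infty$ and, almost surely, for all $m\neq0$,
$$n_m(r)=c_Kr^2+o(r^2).$$
Moreover, if $e^{im\pi}\lambda_j$ are the resonances on $\Lambda_m$, then $r^{-2}\sum_j\delta_{\lambda_j/r}$ converges vaguely on $\C\setminus\{0\}$ to $\frac1{2\pi}\Delta\Phi_K$.
\end{theorem}

\begin{theorem}\label{Upper}
For every bounded potential vanishing outside $K$ and every $m\neq0$,
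$$\limsup_{r\to\infty}\frac2{r^2}\int_1^rn_m(t)\frac{dt}t\le c_K,$$
and no smaller constant has this property.
\end{theorem}

Since $V_0$ is arbitrary, the Weyl law holds for a prevalent potential on $K$, in either the bounded or the smooth class. We make no claim for nonconvex sets or for higher dimensions.

There are two main lemmas. Lemma \ref{First} shows that the determinant whose zeros are the resonances is almost as large as the singular values of a free operator allow. The idea of raising a determinant by successive small changes of the potential, using the symmetry of the operator, comes from Sj\"ostrand's work, see \cite{Sj}. Lemma \ref{Second} finds the growth of these singular values. It uses an extremal contour, in the spirit of Stahl \cite{Sta} and of Gonchar and Rakhmanov \cite{GR}. A theorem of Eremenko and Sodin \cite{ES} will spare us from proving any regularity of this contour.

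\subsection{The link between resonances, Fredholm determinants and a Hankel form}\par
Fix $m\neq0$ and write $r=|\lambda|$, which is always assumed large. Constants may depend on $K$, $m$ and a bound for $\sup|V|$. Operators act on $L^2(K)$ and are identified with their kernels. Transposes are denoted by $A^t$, and singular values by $\sigma_1\geq\sigma_2\geq\cdots$.

The free resolvent has kernel $R(\lambda)=\frac i4H_0^{(1)}(\lambda|X-Y|)$. It satisfies $R(e^{im\pi}\lambda)=R(\lambda)+E(\lambda)$, where
$$E(\lambda)=-\frac{im}2J_0(\lambda|X-Y|)=-\frac{im}{4\pi}\int_0^{2\pi}e^{i\lambda\omega(x)\cdot(X-Y)}\,dx.$$
For $\Im\lambda\geq-3$ and $-\pi/2<\arg\lambda<3\pi/2$, the usual bounds on Hankel functions give
\begin{equation}\label{kernel}
|R|\le C(r|X-Y|)^{-1/2},\qquad|\nabla_XR|\le C(r+|X-Y|^{-1}).
\end{equation}
So the Hilbert--Schmidt norm of $R$ and its norm on $L^\infty$ are $O(r^{-1/2})$. Hence
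$$G=(I+RV)^{-1},\qquad T=VG=G^tV$$
are uniformly bounded on $L^2$ and on $L^\infty$. We have $I+VR(e^{im\pi}\lambda)=(I+VR)(I+TE)$. Consequently the large resonances on $\Lambda_m$ are, with multiplicity, the points $e^{im\pi}\lambda$ where $\Im\lambda>0$ and $\lambda$ is a zero of
$$D_V(\lambda)=\det(I+TE),$$
see \cite{CH}. We will compare $\log|D_V|$ with
$$u(\lambda)=u_K(\lambda)=\sum_j\log^+\sigma_j(E(\lambda)).$$

Replacing $e^{i\lambda\omega\cdot X}$ by its Taylor polynomial of degree less than $l$ approximates $E$ by an operator of rank less than $2l$, with error at most $e^{Cr}(Cr)^l/l!$. So there is an integer $M\le Cr$ with
\begin{equation}\label{tail}
\sum_{j>M}\sigma_j(E)\le e^{-r}.
\end{equation}
Since $\sigma_1(E)\le e^{Cr}$ and $|D_V|\le\prod(1+C\sigma_j(E))$, it follows that
\begin{equation}\label{upper}
u\le Cr^2,\qquad\log|D_V|\le u+Cr.
\end{equation}

We now move to the cylinder. Whenever we work there, $K$ is regular and $\lambda=re^{i\theta}$ with $\theta\in(0,\pi)$ fixed, and constants may depend on $\theta$. Neither $u_K$ nor $h_K$ changes under translation, so we take the origin to be interior to $K$. The map $b$ is harmonic, $|b|^2=\sinh^2y+\sin^2\theta$, and $\partial_xb$ is $b$ rotated through a right angle. Thus the $\varphi_i$ are smooth, and $\Delta\varphi_i$ is at least $|b|$ times the least radius of curvature of $\partial K$. Therefore
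\begin{equation}\label{growth}
ce^{|y|}\le\varphi_i\le Ce^{|y|},\qquad|\nabla\varphi_i|\le Ce^{|y|},\qquad\Delta\varphi_i\geq ce^{|y|}.
\end{equation}

\begin{deff}
$\HH(w)$ is the Hilbert space of holomorphic functions on $Z$ with $\|f\|^2=\int|f|^2e^{-2rw}<\infty$. The Hankel form on $\HH(\varphi_1)\times\HH(\varphi_2)$ is
$$B(f,g)=\int_0^{2\pi}f(x)g(x)\,dx,$$
and $U(r)=\sum_j\log^+\sigma_j(B)$.
\end{deff}

\begin{lemma}\label{PW}
Let $K^-\subset\operatorname{int}K$ and $K\subset\operatorname{int}K^+$, where $K^\pm$ are convex bodies. Then $B$ is compact, at most $Cr$ of its singular values exceed $1$, and
$$u_{K^-}(\lambda)-Cr\log r\le U(r)\le u_{K^+}(\lambda)+Cr\log r.$$
\end{lemma}

\begin{proof}
Let $\mathcal F_1\phi(\alpha)=\int\phi(X)e^{-i\lambda\omega(\alpha)\cdot X}dX$ and $\mathcal F_2\phi(\alpha)=\mathcal F_1\phi(\alpha+\pi)$. Then $\int\phi'E\phi$ is a constant multiple of $B(\mathcal F_1\phi,\mathcal F_2\phi')$. The maps $\mathcal F_i:L^2(K^-)\to\HH(\varphi_i)$ are uniformly bounded, so $\sigma_j(E_{K^-})\le C\sigma_j(B)$. By (\ref{tail}) it remains to show $\sigma_j(B)\le r^C\sigma_j(E_{K^+})$. For this it is enough that each unit vector $f\in\HH(\varphi_1)$ be $\mathcal F_1\phi$ with $\|\phi\|_{L^2(K^+)}\le r^C$. Indeed the solution of least norm is linear in $f$, and $\varphi_2(\alpha)=\varphi_1(\alpha+\pi)$.

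The map $\zeta=\lambda\omega(\alpha)$ identifies $Z$ with the conic $p=0$ in $\C^2$, where $p=\zeta\cdot\zeta-\lambda^2$. By the submean inequality and (\ref{growth}), $|f|\le C\langle\zeta\rangle e^{H(\Im\zeta)}$, with $\langle\zeta\rangle^2=1+|\zeta|^2$. On the set $\langle\zeta\rangle|p|\le1$, the map $\pi(\zeta)=\zeta(1+p/\lambda^2)^{-1/2}$ is a holomorphic retraction onto the conic which moves points by at most $1$. Let $f_0=\eta(\langle\zeta\rangle^2|p|^2)\,f\circ\pi$, where $\eta\in C_c^\infty(-1,1)$ equals $1$ near $0$. Then $|\dbar f_0/p|\le C\langle\zeta\rangle^4e^{H(\Im\zeta)}$.

Solve $\dbar g=\dbar f_0/p$ by \cite[Theorem 4.4.2]{Ho}, with the weight $2H(\Im\zeta)+C\log\langle\zeta\rangle$. Then $f_0-pg$ is an entire extension of $f$, bounded by $Cr^2\langle\zeta\rangle^Ce^{H(\Im\zeta)}$. By the Paley--Wiener--Schwartz theorem it is the Fourier transform of a distribution $\tau$ supported in $K$, of norm $O(r^2)$ in a fixed Sobolev space. Interior elliptic estimates give $|\tau(a)|\le r^C\|a\|_{L^2(K^+)}$ for all solutions of $(\Delta+\lambda^2)a=0$ on $\R^2$. The Hahn--Banach theorem now provides $\phi$.
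\end{proof}

\subsection{Results from potential theory}\par
We collect here the known facts that will be needed. The first is a form of Cartan's lemma, \cite[Lecture 11]{Le}.

\begin{proposition}\label{Cartan}
Let $g$ be holomorphic with $|g|\le1$ on $|\zeta|\le12$, and suppose $|g|\geq e^{-\Theta}$ at some point of the closed unit disc. Then for $L>0$ the set $\{x\in[0,1]:|g(x)|<e^{-L\Theta}\}$ has length at most $Ce^{-cL}$, with absolute constants.
\end{proposition}

For a closed subspace of $\HH(w)$, its {\it density} is $\sup|f(\alpha)|^2e^{-2rw(\alpha)}$, taken over its unit vectors. Densities add under orthogonal sums, and the integral of the density is the dimension.

\begin{proposition}\label{Bergman}
Let $w$ be smooth and let $\rho_w$ be the density of $\HH(w)$. Then $\rho_w/r$ is locally bounded in terms of the local $C^2$ norm of $w$, and $\limsup\rho_w/r\le(\Delta w)_+/2\pi$ pointwise. If $\Delta w\geq c>0$ on $Z$, then $\rho_w/r\to\Delta w/2\pi$.
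\end{proposition}

The upper bound is the submean inequality at the scale $r^{-1/2}$, see \cite{Be}. The lower bound is the usual correction of a Gaussian peak by H\"ormander's estimate.

Let $\mathcal S$ be the class of functions which are locally differences of subharmonic functions in $H^1_{loc}$. It is closed under maxima. Its members are defined outside a polar set, and their Laplacians are signed measures which do not charge polar sets. One may integrate by parts against bounded, compactly supported members of $\mathcal S$. A subharmonic function lying above a subharmonic function in $H^1_{loc}$ is itself in $H^1_{loc}$.

\begin{proposition}\label{Kato}
Let $a,a'\in\mathcal S$.

a) If $a\geq a'$, then $\Delta a\geq\Delta a'$ on $\{a=a'\}$.

b) $\Delta\max(a,a')=\Delta a$ on $\{a>a'\}$.

c) The absolutely continuous part of $\Delta a$ vanishes on $\{a=0\}$.
\end{proposition}

Parts a) and b) can be found in \cite{Fu}, and part c) in \cite{APR}. The next result is special to the plane.

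\begin{theorem}[Eremenko and Sodin, \cite{ES}]\label{ESthm}
If $a,a_0,a_1,a_2$ are subharmonic in a disc and $a=\max(a_j,a_k)$ whenever $j\neq k$, then $a_0+a_1+a_2-a$ is subharmonic.
\end{theorem}

When finitely many measures are compared at a point, we will mean their densities with respect to a common dominating measure, and we ignore null sets of that measure.

\begin{corr}\label{Three}
Let $t_0,t_1,t_2\in\mathcal S$ be nonnegative, with $t_jt_k=0$ for $j\neq k$. At each point where all three vanish, at least one $\Delta t_k$ is zero.
\end{corr}

\begin{proof}
For positive rationals $c_k$, take locally a subharmonic $a$ with $\Delta a=\max_k(c_k\Delta t_k)_+$. Theorem \ref{ESthm} applies to $a_k=a-c_kt_k$ and gives
$$\sum_kc_k\Delta t_k\le2\max_k(c_k\Delta t_k)_+.$$
On the common zero set all $\Delta t_k\geq0$, by Proposition \ref{Kato}a. If all three were positive, $c_k$ close to $1/\Delta t_k$ would violate this inequality.
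\end{proof}

\subsection{An estimate for the determinant of a random potential}\par
In this section $K$ is any convex body, and $\lambda$ is fixed with $\Im\lambda\geq0$. Constants do not depend on $\arg\lambda$. When $D_V\neq0$, put
$$\tilde E=E(I+TE)^{-1},\qquad F=G\tilde EG^t,\qquad A=\sup_{K\times K}|F|.$$
Both kernels are continuous and symmetric, and $\sup|\tilde E|\le CA$. We first show that a small determinant forces $A$ to be large, and then that a large $A$ allows the determinant to be increased.

\begin{lemma}\label{small}
$\log|D_V|\geq u-Cr\log(2+A)$.
\end{lemma}

\begin{proof}
Since $(I+TE)^{-1}=I-T\tilde E$, every $\phi\in L^2(K)$ satisfies
$$\|\phi\|+\|E\phi\|\le C(2+A)\|(I+TE)\phi\|.$$
Let $P$ be the orthogonal projection onto the first $M$ right singular vectors of $E$. Write
$$I+TE=\big(I+TE(I-P)\big)(I+S),$$
so that $S$ has rank at most $M$. By (\ref{tail}) the first factor differs from $I$ by $O(e^{-r})$ in trace norm. Let $\mathcal L$ be the sum of the ranges of $P$ and $S$. It has dimension at most $2M$, and $\det(I+S)$ may be computed on $\mathcal L$. There
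$$\|\phi\|^2+\|EP\phi\|^2\le C^2(2+A)^2\|(I+S)\phi\|^2.$$
Taking determinants of these Hermitian forms gives
$$e^{2u}\le\prod_{j\le M}(1+\sigma_j(E)^2)\le\big(C(2+A)\big)^{4M}|\det(I+S)|^2.\qedhere$$
\end{proof}

From now on let $j=\lceil3\log_2r\rceil$.

\begin{lemma}\label{gain}
If $A\geq r^{13}$, there are $Q,Q'\in\mathcal Q_j$ such that for all $0<\rho\le1$,
$$\max_{|a|,|a'|\le\rho}|D_{V+a\chi_Q+a'\chi_{Q'}}|\geq c\rho r^{-6}A\,|D_V|,$$
where $a,a'$ are complex.
\end{lemma}

\begin{proof}
We have $\tilde E=E-ET\tilde E$. Expanding the left factor $E$ in its Taylor series shows that $\tilde E(\cdot,Y)$ is within $e^{-r}A$, in $C^1(K)$, of a polynomial of degree at most $Cr$. Markov's inequality, $\sup_K|\nabla p|\le C(\deg p)^2\sup_K|p|$, gives $|\nabla_X\tilde E|\le Cr^2A$. Using $G=I-RVG$, (\ref{kernel}) and symmetry, we get $|\nabla F|\le Cr^2A$.

Let $|F(X_0,Y_0)|=A$. By convexity there are squares $Q,Q'\in\mathcal Q_j$ within $Cr^{-3}$ of $X_0$ and $Y_0$ respectively. On $Q\times Q'$ we then have $F=(1+O(1/r))F(X_0,Y_0)$, so
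\begin{equation}\label{square}
\left|\iint\chi_Q(X)\chi_{Q'}(Y)F(X,Y)^2\right|\geq cr^{-12}A^2.
\end{equation}

Let $V'=a\chi_Q+a'\chi_{Q'}$, and let $T'$ be the operator $T$ belonging to $V+V'$. The resolvent identity gives $T'-T=G^tV'(I+GRV')^{-1}G$. Hence
$$q(a,a'):=\frac{D_{V+V'}}{D_V}=\det\big(I+(T'-T)\tilde E\big)=\det\big(I+V'(I+GRV')^{-1}F\big).$$
The quadratic part of $\log q$ is $-\frac12\operatorname{tr}(V'FV'F)-\operatorname{tr}(V'GRV'F)$. The coefficients of the second term are $O(A)$, since $R$ is Hilbert--Schmidt. Because $F$ is symmetric, the coefficient of $aa'$ in the first term is, up to sign, the integral in (\ref{square}). So $|\partial_a\partial_{a'}\log q(0)|\geq cr^{-12}A^2$. As $q(0)=1$, Cauchy's inequalities bound the same quantity by $2\rho^{-2}\max|q|^2$.
\end{proof}

\begin{lemma}\label{First}
For $V=V_0+W$ and $\Im\lambda\geq0$,
$$\mathbb E\,\big|\log|D_V(\lambda)|-u(\lambda)\big|\le Cr\log^3r.$$
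\end{lemma}

\begin{proof}
Condition on the $\xi_Q$ with $Q\notin\mathcal Q_j$. The potential is then
$$V_z=V_*+e^{-j^2}\sum_{Q\in\mathcal Q_j}z_Q\chi_Q,$$
where $z$ is uniform in $[-1,1]^N$, $N\le Cr^6$, and $V_*$ is bounded by a fixed constant. By (\ref{upper}) we may choose $C_0$ so that
$$\Psi(z):=u+C_0r-\log|D_{V_z}|\geq1$$
for all complex $z$ with $|z|_\infty\le25$. Let $\Theta=C_1r\log^2r$, with $C_1$ large.

\smallskip\noindent
Claim: there is a complex $z^0$ with $|z^0|_\infty\le\frac14$ and $\Psi(z^0)\le\Theta$.

We may assume $D_{V_*}\neq0$. Otherwise replace $V_*$ by $\zeta V_*$ and let $\zeta\to1$, noting that $D_{\zeta V_*}$ is holomorphic in $|\zeta|<2$ and equals $1$ at $0$.

Suppose $|z|_\infty\le1$ and $\Theta<\Psi(z)<\infty$. Lemma \ref{small} gives $\Psi(z)\le Cr\log(2+A)$, so $\log A$ is at least a large multiple of $\log^2r$. Apply Lemma \ref{gain} with $\rho=e^{-j^2}A^{-1/2}$. Since $j^2\le C\log^2r$, we obtain $z'$ with
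$$\Psi(z')\le\Psi(z)-1,\qquad|z'-z|_\infty\le2A^{-1/2}\le\Psi(z)^{-2}.$$
Starting from $z=0$, repeat this until $\Psi\le\Theta$. The total displacement is at most $\sum_{i\geq0}(\Theta+i)^{-2}\le\frac14$. This proves the claim.

\smallskip
Proposition \ref{Cartan} on the line $\Re z^0+\zeta\Im z^0$ gives a real $z^1$ with $|z^1|_\infty\le\frac12$ and $\Psi(z^1)\le C\Theta$. As in \cite{BG}, we now use rays from this point. A uniform point of the cube can be written as $z^1+\varrho(z^2-z^1)$, where $z^2$ lies on the boundary and $\varrho$ is independent of $z^2$, with density $N\varrho^{N-1}\le N$ on $[0,1]$. Applying Proposition \ref{Cartan} on each ray,
$$Prob(\Psi>L\Theta)\le CNe^{-cL}.$$
Hence $\mathbb E\Psi\le C\Theta\log r$, and the lemma follows.
\end{proof}

\subsection{A minimization problem on the cylinder}\par
We return to a regular $K$ and a fixed $\theta$. To count the singular values of $B$ above $e^{rs}$, we relax the problem defining $h_K$ and introduce a level $s$. Let $\varphi=\varphi_1+\varphi_2$, $s_0=\max_{y=0}\varphi$, and $0\le s\le s_0$. Given $v_1,v_2$, write
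$$w_i=\varphi_i-v_i,\qquad v=v_1+v_2,\qquad\Sigma=w_1+w_2-s.$$

\begin{deff}
Nonnegative $v_1,v_2\in H^1_{loc}(Z)$ are admissible at level $s$ if $I(v_1,v_2)<\infty$ and
$$\Sigma=t_0+t_1-t_2,$$
where the $t_k\in H^1_{loc}$ are nonnegative, $t_jt_k=0$ for $j\neq k$, and
\begin{equation}\label{ends}
\int_{y>0}t_1+\int_{y<0}t_0<\infty.
\end{equation}
The infimum of $I$ over these pairs is denoted by $J(s)$.
\end{deff}

A smooth compactly supported pair with $\Sigma\le0$ on a curve around $Z$ is admissible: take $t_0$ and $t_1$ to be the parts of $\Sigma_+$ above and below the curve. Hence $J$ is finite, and
\begin{equation}\label{easy}
J(0)\le h_K(\theta),\qquad J(s_0)=0.
\end{equation}
Below, $\eta_L(y)\in[0,1]$ denotes a smooth cutoff, with derivatives bounded independently of $L$, which equals $1$ for $|y|\le L$ and $0$ for $|y|\geq L+1$.

\begin{lemma}\label{exist}
The infimum $J(s)$ is attained, $J$ is lower semicontinuous, and $J(0)>0$.
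\end{lemma}

\begin{proof}
We first bound the integrals in (\ref{ends}) by $C(1+I)$. For large $y$ let $\tau=\min\big(t_1/(\varphi-s),\frac12\big)$, so that $t_1\le Ce^y\tau$. Where $0<\tau<\frac12$ we have $\tau=1-v/(\varphi-s)$ and $v\geq ce^y$. Elsewhere $\nabla\tau=0$ almost everywhere. So by (\ref{growth}),
$$|\nabla\tau|\le Ce^{-2y}\big(|\nabla v|^2+ve^y\big).$$
As $\tau$ is integrable, it follows that $\int\tau(x,y)\,dx\le Ce^{-2y}I$. This gives the bound for $t_1$, and $t_0$ is treated in the same way.

Now take admissible pairs at levels tending to $s$, with $I$ bounded. All the $v_i$ and $t_k$ are bounded in $H^1_{loc}$, so a subsequence converges weakly and almost everywhere. By Fatou's lemma the limit is admissible at level $s$, and $I$ is lower semicontinuous along the subsequence. This proves the first two assertions.

If $J(0)=0$ then $v=0$ is admissible at level $0$. The function $t_0/\varphi\in H^1_{loc}$ then takes only the values $0$ and $1$, so it is constant. This contradicts (\ref{ends}).
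\end{proof}

\begin{lemma}\label{EL}
A minimizer has the following properties.

a) $w_1,w_2,t_0,t_1$ are subharmonic.

b) For some $L_0$, $t_1=0$ when $y\geq L_0$ and $t_0=0$ when $y\le-L_0$.

c) $\Delta v_1=0$ on $\{v_1=0\}$, and $\Delta w_1=0$ on $\{v_1=0\}\cap\{\Sigma=0\}$.

d) $\Delta w_1\le\min(\Delta t_0,\Delta t_1)$ on $\{v_1>0\}\cup\{\Sigma=0\}$.
\end{lemma}

\begin{proof}
Let $\eta\in C_c^\infty(Z)$ with $0\le\eta\le1$.

a) We may replace $w_i$ by $w_i-\ep\eta$, and $t_0,t_1$ by $(t_0-\ep\eta)_+,(t_1-\ep\eta)_+$. The first variation gives $\Delta w_i\geq0$. For $k=0,1$, test $\Delta\Sigma\geq0$ against $\eta\min(t_k/\ep,1)$ and let $\ep\to0$ to get $\Delta t_k\geq0$.

From now on we use the upper semicontinuous representatives of these four functions. Then $t_0+t_1=\max(t_0,t_1)=\Sigma_+$ everywhere, and $t_2\in\mathcal S$.

b) Since $I<\infty$ and (\ref{ends}) holds, there are arbitrarily high circles on which the $t_k$ are continuous, $v\le1$, and $\int t_1dx<1$. On such a circle $t_0+t_1\geq1$ and $t_0t_1=0$, which forces $t_1=0$. The mean of $t_1$ over circles is a nonnegative convex function of $y$, so it vanishes for all large $y$. The other end is the same.

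c) On $\{v_1=0\}$, Proposition \ref{Kato}a and part a) give $0\le\Delta v_1\le\Delta\varphi_1$. So $\Delta v_1$ is absolutely continuous there, and vanishes by Proposition \ref{Kato}c. In particular $\Delta w_1$ is absolutely continuous on this set. As $0\le\Delta w_1\le\Delta\Sigma$, Proposition \ref{Kato}c applied to $\Sigma$ gives the second assertion.

d) By c) we need only consider $\{v_1>0\}$. We use the variation familiar from segregation problems, \cite{CTV}. Let $\phi=\eta\min(v_1,1)$ and $d=t_0-t_1-t_2$, and set
$$t_0'=(d+\ep\phi)_+,\qquad t_1'=(t_1-\ep\phi)_+,\qquad t_2'=(t_2-\ep\phi)_+.$$
Define $w_1',w_2'$ by
$$w_1'+w_2'-s=\Sigma':=t_0'+t_1'-t_2',\qquad w_1'-w_2'=w_1-w_2+\ep\phi.$$
Since $|\Sigma'-\Sigma|\le\ep\phi$, we have $w_1'\le w_1+\ep\phi\le\varphi_1$ and $w_2'\le w_2$. So the new pair is admissible.

Under compactly supported changes, $4\pi I$ varies as the integral of
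$$|\nabla w_1|^2+|\nabla w_2|^2=\tfrac12|\nabla\Sigma|^2+\tfrac12|\nabla(w_1-w_2)|^2.$$
The $t_k'$ are positive on disjoint sets and $t_0'-t_1'-t_2'=d+\ep\phi$. Hence $|\nabla\Sigma'|=|\nabla(d+\ep\phi)|$, and the first variation gives $\int\nabla\phi\cdot\nabla(d+w_1-w_2)\geq0$. Now $d+w_1-w_2=2(w_1-t_1)-s$, so $\int\phi\,\Delta(w_1-t_1)\le0$. As $\eta$ is arbitrary, $\Delta w_1\le\Delta t_1$ on $\{v_1>0\}$. Exchanging $t_0$ and $t_1$ completes the proof.
\end{proof}

\begin{lemma}\label{slope}
If $s>0$ and $(v_1,v_2)$ is a minimizer at level $s$, then
$$\limsup_{\ep\downarrow0}\frac{J(s-\ep)-J(s)}\ep\le\frac1{2\pi}\int_{\{v_1>0\}}\Delta\varphi_1.$$
\end{lemma}

\begin{proof}
Take $L>L_0$ and $0<\ep<\kappa$, and let $\phi=\eta_L(1-|\Sigma|/\kappa)_+$. Replace $w_1$ by $w_1-\ep\phi$ and $s$ by $s-\ep$. On $|y|\le L$ this changes $\Sigma$ to $\Sigma+\ep\min(|\Sigma|/\kappa,1)$, a Lipschitz function of $\Sigma$ with the same sign, so the splitting persists there. For $y\geq L_0$ we assign the positive part to $t_0$, and for $y\le-L_0$ to $t_1$. The new pair is thus admissible at level $s-\ep$, and
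$$J(s-\ep)\le J(s)+\frac\ep{2\pi}\int\phi\,\Delta w_1+O(\ep^2).$$
As $\kappa\to0$ the integral tends to $\int_{\{\Sigma=0\}}\eta_L\Delta w_1$. By Lemma \ref{EL}c this is at most
$$\int_{\{v_1>0\}}\eta_L\Delta w_1=\int_{\{v_1>0\}}\eta_L\Delta\varphi_1-\int_Zv_1\Delta\eta_L.$$
Since $v_1$ is integrable, the last term tends to $0$ as $L\to\infty$.
\end{proof}

\subsection{The second main lemma}\par
We will now show that $U(r)/r^2$ tends to $J(0)$. The upper bound comes from moving the contour in $B$. For the lower bound we must exclude any further cancellation, and this is done by the following maximum principle.

\begin{lemma}\label{compare}
Fix $s\in[0,s_0]$ and a minimizer at level $s$. Let $f=f_r\in\HH(\varphi_1)$ be unit vectors such that $|B(f,g)|\le e^{rs}\|g\|$ for all $g\in\HH(\varphi_2)$. If $r^{-1}\log|f_r|$ converges in $L^1_{loc}$ to a subharmonic function $\gamma$ along a sequence $r\to\infty$, then $\gamma\le w_1$.
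\end{lemma}

\begin{proof}
Let $\psi=s-\varphi_2$, and write $\dbar=\partial/\partial\overline\alpha$. Let $\vartheta(y)$ be smooth, equal to $1$ for $y\le-1$ and to $0$ for $y\geq1$. By Cauchy's theorem $\int fg\,\dbar\vartheta=-\frac i2B(f,g)$. So there is a function $e$ with $\int|e|^2\exp(-2r\psi)\le1$ such that
$$\int(f\dbar\vartheta-e)g=0\qquad\text{for all }g\in\HH(\varphi_2).$$
Subtracting a wide bump function of $y$ from $\varphi_2$, we get a smooth $\phi\le\varphi_2$ with $\Delta\phi\geq c>0$, with $\phi\le-\varphi_1$ for $|y|\le1$, and with $\phi=\varphi_2$ for large $|y|$. Note that $\HH(\phi)=\HH(\varphi_2)$ as sets.

For $k\in L^2(\exp(-2r\phi))$, H\"ormander's estimate solves $\dbar g=k$ with $\|g\|\le C\|k\|$ in the same space. The functional $k\mapsto-\int(f\dbar\vartheta-e)g$ is therefore well defined, and its norm is at most $C\exp(rs)$. It is represented by a function $\ell$ with
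\begin{equation}\label{ell}
\dbar\ell=f\dbar\vartheta-e,\qquad\int|\ell|^2\exp(2r(\phi-s))\le C.
\end{equation}
Put
$$f_0=\ell-\vartheta f,\qquad f_1=f_0+f,\qquad f_2=f,$$
so that $\dbar f_0=\dbar f_1=-e$. We compare these three functions with
$$\beta_0=s-w_2+t_1,\qquad\beta_1=s-w_2+t_0,\qquad\beta_2=w_1.$$
For $k=0,1$ we have $\beta_k=w_1-t_k+t_2$ and $\beta_k\geq\psi$.

Fix $\ep>0$, and cover $Z$ by countably many discs $\mathcal O$ on which $\psi$ oscillates by less than $\ep$. On $\mathcal O$, adding the Cauchy transform of $e|_{\mathcal O}$ makes $f_0$ and $f_1$ holomorphic. It changes them by at most $C\exp(r\sup_{\mathcal O}\psi)$ in $L^2(\mathcal O)$. Along a subsequence, $r^{-1}\log$ of the moduli of the three holomorphic functions converge on each disc to $\gamma_0,\gamma_1$ and $\gamma_2=\gamma\le\varphi_1$. These limits are subharmonic or identically $-\infty$. The linear relation between the three functions shows that
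\begin{equation}\label{twice}
\text{each $\gamma_k$ is at most the maximum of the other two.}
\end{equation}
Let
$$N=\max_k(\gamma_k-\beta_k-\ep)_+.$$
Since $\beta_k+\ep>\sup_{\mathcal O}\psi$ for $k=0,1$, this is the limit in measure of $\max_k(r^{-1}\log|f_k|-\beta_k-\ep)_+$. So $N$ does not depend on the disc.

For large $y$, (\ref{ell}) shows that the term $k=0$ vanishes, and $N\le v_1$ there by Lemma \ref{EL}b. The same bound holds for large $-y$, where $f_1=\ell$. Thus $N$ is integrable on $Z$.

\smallskip\noindent
Claim: $N$ is subharmonic.

Granting this, the mean of $N$ over circles is a nonnegative, convex, integrable function of $y$, so $N=0$. Hence $\gamma\le w_1+\ep$, and the lemma follows.

To prove the claim we work on one disc. Replace each $\gamma_k$ by $\max(\gamma_k,w_1-\sup_{\mathcal O}\varphi)$. This preserves $N$, (\ref{twice}) and the bound $\gamma_2\le\varphi_1$, and it puts all our functions in $\mathcal S$. Call $k$ {\it active} at a point if $N=\gamma_k-\beta_k-\ep>0$ there. By Proposition \ref{Kato}a, $\Delta N\geq0$ where $N=0$, and $\Delta N\geq-\Delta\beta_k$ where $k$ is active. So it suffices to find, at each point with $N>0$, an active $k$ with $\Delta\beta_k\le0$.

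Where one $t_j$ is positive, the other two vanish together with their Laplacians, by Proposition \ref{Kato}b. In view of Corollary \ref{Three}, the following cases are therefore exhaustive.

Case i: $t_1=0$ and $\Delta t_1=0$. Here $\beta_1=\max(\beta_0,\beta_2)$, so (\ref{twice}) shows that $0$ or $2$ is active. We have $\Delta\beta_0=-\Delta w_2\le0$. If $2$ is active then $w_1<\gamma_2\le\varphi_1$, and Lemma \ref{EL}d gives $\Delta\beta_2\le\Delta t_1=0$.

Case ii: $t_0=0$ and $\Delta t_0=0$. This is symmetric to Case i.

Case iii: all $t_k$ vanish and $\Delta t_2=0$. The three $\beta_k$ are equal, so two indices are active by (\ref{twice}), and one of them is $0$ or $1$. Also $\Delta w_1+\Delta w_2=\Delta t_0+\Delta t_1$. Lemma \ref{EL}d then gives $\Delta w_2\geq\max(\Delta t_0,\Delta t_1)$. Hence $\Delta\beta_0\le0$ and $\Delta\beta_1\le0$.
\end{proof}

\begin{lemma}\label{Second}
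$\displaystyle\lim_{r\to\infty}r^{-2}U(r)=J(0)=h_K(\theta)$.
\end{lemma}

\begin{proof}
We begin with the lower bound. Let
$$\nu_r(s)=r^{-1}\#\{j:\sigma_j(B)>e^{rs}\},\qquad\nu=\liminf_{r\to\infty}\nu_r.$$
For $s\geq0$ the function $\nu$ is bounded and nonincreasing, and $U(r)=r^2\int_0^\infty\nu_r$.

Fix $s\in(0,s_0]$ and a minimizer at level $s$. Let $\mathcal L\subset\HH(\varphi_1)$ be the orthogonal complement of the singular vectors with $\sigma_j>e^{rs}$. Lemma \ref{compare} applies to its unit vectors. By the compactness of subharmonic functions and Hartogs' lemma, the density of $\mathcal L$ tends to zero uniformly on compact subsets of the open set $\{v_1>0\}$. The density of $\mathcal L^\perp$ has integral $r\nu_r(s)$, so Proposition \ref{Bergman} and Lemma \ref{slope} give
$$\nu(s)\geq\frac1{2\pi}\int_{\{v_1>0\}}\Delta\varphi_1\geq\limsup_{\ep\downarrow0}\frac{J(s-\ep)-J(s)}\ep.$$
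Let $0\le a<a'\le s_0$ and $\delta>0$. The set of $s\in[a,a']$ with $J(s)\le J(a')+(\nu(a)+\delta)(a'-s)$ is closed by Lemma \ref{exist}. By the last display its least element is $a$. Thus $J(a)-J(a')\le\nu(a)(a'-a)$. Summing over fine partitions, and using (\ref{easy}) and Fatou's lemma, we find
$$J(0)\le\int_0^{s_0}\nu\le\liminf r^{-2}U(r).$$

For the upper bound, first let $(v_1,v_2)$ be a smooth compactly supported pair as in the definition of $h_K$, with curve $\Gamma$. Moving the integral in $B$ to $\Gamma$ and using the submean inequality, we see that $B$ has norm at most $Cr^2$ on $\HH(w_1)\times\HH(w_2)$. The identity maps $S_i:\HH(\varphi_i)\to\HH(w_i)$ do not decrease norms, and $S_i^*S_i-I$ is of trace class. At most $Cr$ singular values contribute to $U$, so taking exterior powers gives
$$U(r)\le\tfrac12\sum_i\log\det S_i^*S_i+Cr\log r.$$
Differentiating the determinant along the weights $\varphi_i-\tau v_i$ gives
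$$\tfrac12\log\det S_i^*S_i=r\int_0^1\int_Zv_i\,\rho_{\varphi_i-\tau v_i}\,d\tau.$$
So by Proposition \ref{Bergman},
\begin{equation}\label{smooth}
\limsup r^{-2}U(r)\le I(v_1,v_2)+\frac1{2\pi}\sum_i\int v_i\,(\Delta w_i)_-.
\end{equation}

Now let $(v_1,v_2)$ be a minimizer at level $0$. For $\ep>0$ the sets
$$\{t_0\geq\ep\}\cup\{y\geq L_0+1\},\qquad\{t_1\geq\ep\}\cup\{y\le-L_0-1\}$$
are closed and disjoint. Take a smooth function equal to $0$ on the first and $1$ on the second. A regular level set contains a simple closed curve $\Gamma$ around $Z$, and $w_1+w_2<\ep$ on $\Gamma$. For large $L$ put
$$v_i'=(\eta_Lv_i)*\varrho_\delta+\ep\,\eta_{L_0+1},\qquad w_i'=\varphi_i-v_i',$$
where $\varrho_\delta$ is a mollifier. By upper semicontinuity, $w_1'+w_2'\le0$ on $\Gamma$ for small $\delta$. Moreover
$$\Delta(\varphi_i-\eta_Lv_i)\geq-2\nabla\eta_L\cdot\nabla v_i-v_i\Delta\eta_L,$$
and the $H^1$ norm of $v_i$ on $L\le|y|\le L+1$ tends to zero as $L\to\infty$, since $I<\infty$. Let $\delta\to0$, then $\ep\to0$, and then $L\to\infty$. We get $I(v_1',v_2')\to J(0)$ and $\int v_i'(\Delta w_i')_-\to0$. Hence $h_K(\theta)\le J(0)$, and (\ref{smooth}) gives $\limsup r^{-2}U(r)\le J(0)$. With (\ref{easy}) this proves the lemma.
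\end{proof}

\begin{corr}\label{limit}
For every convex body $K$ and every $0<\theta<\pi$,
$$\lim_{r\to\infty}r^{-2}u_K(re^{i\theta})=h_K(\theta)>0.$$
\end{corr}

\begin{proof}
Choose a regular $K'$ with $K\subset\operatorname{int}K'$ and $(1+\ep)^{-1}K'\subset\operatorname{int}K$. By definition $h_{tK'}=t^2h_{K'}$. So Lemmas \ref{PW} and \ref{Second} give
$$(1+\ep)^{-2}h_{K'}(\theta)\le\liminf r^{-2}u_K\le\limsup r^{-2}u_K\le h_{K'}(\theta).$$
As $\ep$ is arbitrary the limit exists, and it is positive by Lemma \ref{exist}. If $K$ is regular we may take $K'$ to be a dilate of $K$, so the limit is $h_K$. Since $u_K$ increases with $K$, in general the limit is the infimum of $h_{K'}$ over regular $K'\supset K$.
\end{proof}

\subsection{Proof of the main results}\par
It remains to turn these estimates into a count of zeros. In order to include the resonances near the two edges of the sheet, we extend $\log|D_V|$ to a subharmonic function across the real axis.

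\begin{lemma}\label{glue}
For each bounded $V$ vanishing outside $K$ there is a subharmonic function $\Phi$ on a set $\{|\lambda|>r_0\}$ with the following properties.

a) $\Phi=\log|D_V|+O(1)$ for $\Im\lambda\geq0$, and $\Phi=O(|\lambda|)$ for $\Im\lambda\le0$.

b) $\frac1{2\pi}\Delta\Phi=\sum\delta_{\lambda_j}+\mu$, where $e^{im\pi}\lambda_j$ are the resonances on $\Lambda_m$ with $|\lambda_j|>r_0$, and $\mu\geq0$ has mass $O(r)$ in $\{|\lambda|\le r\}$.
\end{lemma}

\begin{proof}
In the strip $|\Im\lambda|\le3$, $E$ is a product of two operators with bounded kernels, so its trace norm is bounded. Its operator norm is $O(r^{-1/2})$, by the decay of $J_0$. Hence $|\log|D_V||<C_2$ in this strip, for large $r$. Define $\Phi$ to be $\log|D_V|$ for $\Im\lambda\geq1$, to be $\max(\log|D_V|,-C_2\Im\lambda)$ for $|\Im\lambda|\le1$, and to be $-C_2\Im\lambda$ for $\Im\lambda\le-1$. It is subharmonic and satisfies a). The measure $\mu$ is supported in $|\Im\lambda|\le1$. Since $\Phi$ is bounded in the wider strip, $\mu$ has bounded mass in each unit square, after increasing $r_0$.
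\end{proof}

\noindent{\bf Theorem \ref{Weyl}} {\it For $V=V_0+W$, almost surely, $r^{-2}\sum\delta_{\lambda_j/r}\to\frac1{2\pi}\Delta\Phi_K$ and $n_m(r)=c_Kr^2+o(r^2)$, where $0<c_K<\infty$.}

\begin{proof}
By Corollary \ref{limit} and (\ref{upper}), $h_K$ is measurable, positive and bounded, so $0<c_K<\infty$. There are countably many sheets, so we may fix $m$. Let
$$\mathcal A_k=\{2^k\le|\lambda|\le2^{k+1},\ \Im\lambda>0\}.$$
By Lemma \ref{First} the expectation of $\int_{\mathcal A_k}\big|\log|D_V|-u\big|$ is at most $Ck^38^k$. By Markov's inequality and the Borel--Cantelli lemma, almost surely this integral is $O(k^58^k)=o(16^k)$.

Combine this with Corollary \ref{limit}, dominated convergence and Lemma \ref{glue}a. We obtain, almost surely,
$$r^{-2}\Phi(r\lambda)\longrightarrow\Phi_K(\lambda)\qquad\text{in }L^1_{loc}(\C\setminus\{0\}).$$
Taking Laplacians and using Lemma \ref{glue}b gives the vague convergence.

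The limiting measure is homogeneous of degree $2$, so it gives no mass to circles centered at $0$. The mean of $\Phi_K$ over $|\lambda|=t$ is $c_Kt^2/2$, so the mass of $\{\frac12<|\lambda|\le1\}$ is $\frac34c_K$. Hence
$$n_m(r)-n_m(r/2)=\tfrac34c_Kr^2+o(r^2).$$
Summing this over $r,r/2,r/4,\ldots$ finishes the proof.
\end{proof}

\noindent{\bf Theorem \ref{Upper}} {\it For every bounded $V$ vanishing outside $K$, $\int_1^rn_m(t)\frac{dt}t\le\frac12c_Kr^2+o(r^2)$, and the constant is optimal.}

\begin{proof}
Apply Jensen's formula to $\Phi$ on an annulus with outer radius $r$. By Lemma \ref{glue} and (\ref{upper}),
$$\int_1^rn_m(t)\frac{dt}t\le\frac1{2\pi}\int_0^{2\pi}\Phi(re^{i\theta})\,d\theta+O(\log r)\le\frac1{2\pi}\int_0^\pi u(re^{i\theta})\,d\theta+O(r).$$
By Corollary \ref{limit} and dominated convergence, the right side is $\frac12c_Kr^2+o(r^2)$. Theorem \ref{Weyl} shows that equality holds for almost every $W$.
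\end{proof}

\end{document}
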